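\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\def\arXiv#1{\href{http://arxiv.org/abs/#1}{arXiv:#1}}
\def\smallsection#1{\smallskip\noindent\textbf{#1}.}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newtheorem{thm}{Theorem}
\newtheorem{lemm}{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Localized vs.~extended in the semiclassical limit]{Localized vs.~extended\\ in the semiclassical limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Discrete and continuous Schr\"odinger operators with the same slowly varying periodic potential have asymptotically equal ground state energies. We show that their spectral types are typically opposite. In every dimension, for almost every smooth potential, however weak, and for all small Diophantine values of the semiclassical parameter, the discrete operator exhibits Anderson localization at the energies at which the classically allowed region has bounded components. This remains true for potentials analytic in a thin strip, and in dimension one it gives metal--insulator transitions near the classical separatrices. The same argument proves Anderson localization at the bottom of the spectrum for typical quasiperiodic Schr\"odinger operators on $\RR^n$, for every $n$.
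\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $\TT=\RR/\ZZ$ and $V\in C^\infty(\TT^n;\RR)$. For $h>0$ and $\theta\in\TT^n$ consider the operators
\begin{equation}\label{eq:Pd}
(P_{\rm d}(h,\theta)v)(\gamma):=\sum_{j=1}^n\big(2v(\gamma)-v(\gamma+e_j)-v(\gamma-e_j)\big)+V(\theta+h\gamma)v(\gamma)
\end{equation}
on $\ell^2(\ZZ^n)$ and $P_{\rm c}(h):=-\Delta+V(hx)$ on $L^2(\RR^n)$. Following a question of Detherage--Stier--Srivastava \cite{DSS}, Becker--Wittsten--Zworski \cite{BWZ} proved that the ground state energies of $P_{\rm d}(h,0)$ and $P_{\rm c}(h)$ have ratio $1+\mathcal O(h)$ when the wells of $V$ are separated by a barrier. They also pointed out that the comparison leaves the nature of the spectrum open. The spectrum of $P_{\rm c}(h)$ is absolutely continuous \cite{Th}, while that of $P_{\rm d}$ depends on the arithmetic of $h$. Here we determine the spectral type of $P_{\rm d}$ below the barrier for typical $V$, in every dimension.

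The proof applies equally to continuous quasiperiodic operators, so we set up both cases at once. Let
\begin{equation}\label{eq:P}
P=P(h,\theta):=-\Delta+V(\theta+h\Omega x)\ \text{ on }L^2(X),\qquad V\in C^\infty(\TT^b;\RR),\quad \theta\in\TT^b,
\end{equation}
where one of the following holds:
\begin{itemize}
\item[(D)] $X=\ZZ^n$, $b=n$, $\Omega=I$ and $P=P_{\rm d}$. We put $S:=[0,4n]$.
\item[(C)] $X=\RR^n$ and $\Omega$ is a real $b\times n$ matrix. We put $S:=[0,\infty)$.
\end{itemize}
In both cases $S=\Spec(-\Delta)$. We write $|\cdot|$ for the maximum norm and $Q(x,t):=\{y\in\RR^n:|y-x|\le t\}$.

An energy $E$ is called \emph{confined} if, for every $\theta$, all connected components of the classically allowed region
$\{y\in\RR^n: E-V(\theta+\Omega y)\in S\}$
are bounded. Under the barrier assumption of \cite{BWZ}, all energies below the barrier are confined. In quantitative terms, $V$ has an \emph{$(\eta,\rho,L)$-barrier on $J\subset\RR$}, where $\eta>0$ and $0<\rho\le1\le L$, if for all $E\in J$ and $\theta\in\TT^b$ there is an open set $U$ with
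\begin{equation}\label{eq:barrier}
0\in U\subset Q(0,L),\qquad \dist(y,\partial U)\le\rho\ \Longrightarrow\ \dist(E-V(\theta+\Omega y),S)\ge\eta .
\end{equation}
There is such a barrier on every compact set of confined energies (see \S\ref{s:sep}). The decay rate inside the barrier is the number $\mu>0$ given by $2\cosh\mu=2+\eta$ in case (D) and by $\mu^2=\eta$ in case (C).

Typical potentials are defined as follows. Let $(Y_m)_{m\in\ZZ^b}$ be the real trigonometric orthonormal basis of $L^2(\TT^b)$, with $Y_{\pm m}$ the cosine and sine of frequency $m$. Fix \emph{any} $V_0\in C^\infty(\TT^b;\RR)$ and rapidly decreasing numbers $a_m>0$, and put
\begin{equation}\label{eq:V}
V=V_0+\sum_{m\in\ZZ^b}a_mg_mY_m,\qquad g_m\ \text{independent standard Gaussians}.
\end{equation}
The $a_m$ may be as small as we like, subject to a lower bound on their rate of decay. Since $V_0$ is arbitrary, an almost sure property is prevalent in the sense of \cite{HSY}. For each realization, $V$ is a smooth periodic function and $P$ is quasiperiodic.

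We say that $P$ is \emph{localized in $J$ with rate $\alpha>0$} if the range of $1_J(P)$ has an orthonormal basis of eigenfunctions $u_j$ such that
\begin{equation}\label{eq:loc}
\sum_j|u_j(x)u_j(y)|\le C_x\,e^{-\alpha|y|},\qquad x,y\in X .
\end{equation}
The spectrum in $J$ is then pure point, the eigenfunctions decay exponentially, and \eqref{eq:loc} bounds the kernel of $e^{-itP}1_J(P)$ uniformly in time. Finally, for $\tau>1$ let
\[
\mathcal D_\tau:=\{h\in(0,1):\ \dist(\gamma h,\ZZ)\ge(\gamma+1/h)^{-\tau}\ \text{ for all integers }\gamma\ge1\}.
\]
The set $(0,t)\setminus\mathcal D_\tau$ has measure $\mathcal O(t^\tau)$, and $\tau$ can be taken arbitrarily large.

\begin{thm}\label{t:d}
There is $c_n>0$ such that, in case {\rm (D)}, the following holds for almost every $V$ in \eqref{eq:V}. Suppose that $V$ has an $(\eta,\rho,L)$-barrier on a compact interval $J$, and that
\begin{equation}\label{eq:delta}
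\inf_m a_me^{\delta|m|}>0\quad\text{for some }\ 0<\delta<c_n\rho\mu/L .
\end{equation}
Then for every $\tau>1$ there are $h_0,\alpha>0$ such that for \emph{all} $h\in\mathcal D_\tau\cap(0,h_0)$:
\begin{itemize}
\item[(i)] for almost every $\theta$, $P(h,\theta)$ is localized in $J$ with rate $\alpha$;
\item[(ii)] for every $\theta$, the spectral measures of $P(h,\theta)$ restricted to $J$ are carried by a set of Hausdorff dimension zero.
\end{itemize}
If $\theta$ is fixed in advance, for instance $\theta=0$, then almost surely $P(h,\theta)$ is localized in $J$ for almost every $h\in\mathcal D_\tau\cap(0,h_0)$.
\end{thm}

If $\log(1/a_m)=o(|m|)$, then \eqref{eq:delta} holds for every barrier. Hence, for typical $V$ in $C^\infty$ or in any Gevrey class of index $s>1$, \emph{classical confinement implies Anderson localization}. No largeness of $V$ is needed. The choice $a_m=e^{-\delta|m|}$ gives real analytic potentials, and the admissible width of the strip tends to infinity with the height of the barrier. Some restriction of the form \eqref{eq:delta} is necessary. Indeed, for $n=1$ and analytic $V$, Bourgain--Jitomirskaya \cite{BJ} showed that small multiples of $V$ give absolutely continuous spectrum, with a threshold independent of the Diophantine frequency.

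In case (C) we assume that
\begin{equation}\label{eq:Omega}
\dist(\Omega y,\ZZ^b)\ge c\,|y|^{-\nu},\qquad y\in\RR^n,\quad |y|\ge1 .
\end{equation}
For $b>n$ and any $\nu>n/(b-n)$ this holds for almost every $\Omega$.

\begin{thm}\label{t:c}
In case {\rm (C)}, assume \eqref{eq:Omega} and $a_m\ge c\exp(-C|m|^\beta)$ with $0<\beta<1/\nu$. Then, for almost every $V$ in \eqref{eq:V} and every compact interval $J$ of confined energies, there are $h_0,\alpha>0$ such that {\rm (i)} and {\rm (ii)} hold for all $0<h<h_0$.
\end{thm}

After rescaling, this is a statement about $-\Delta+\lambda V(\theta+\Omega x)$ on $\RR^n$ for all large $\lambda$. For almost every $\Omega$ it covers typical smooth potentials for all $b>n$, all Gevrey classes for $b=2n$, and analytic potentials in any strip for $b>2n$. In both theorems, almost surely all energies near $\min V$ are confined (see \S\ref{s:sep}), so the bottom of the spectrum is covered whenever the hypothesis on $a_m$ holds. The statements are not vacuous: the usual quasimodes show that $\Spec P$ approaches every point of $S+V(\theta+\Omega\RR^n)$ as $h\to0$.

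For $n=1$, in case (D), the energies which are not confined form the interval $[\max V,4+\min V]$, empty if $\max V-\min V>4$. In that interval the conclusion of Theorem \ref{t:d} fails.

\begin{thm}\label{t:ac}
Let $n=1$, let $V$ be real analytic, and let $J\subset(\max V,4+\min V)$ be a compact interval. For all sufficiently small irrational $h$ and almost every $\theta$, the spectrum of $P_{\rm d}(h,\theta)$ in $J$ is purely absolutely continuous.
\end{thm}

This is a short consequence of Avila's theory \cite{Av1,Av2,Av3}, and we include it to complete the picture. Take a nonconstant analytic $V_0$ with $\max V_0-\min V_0<4$, fix $\epsilon>0$, and let $a_m=\sigma e^{-\delta|m|}$ with $\delta$ small. Barriers persist under uniformly small perturbations. So, with probability tending to one as $\sigma\to0$, for all small $h\in\mathcal D_\tau$ and almost every $\theta$, the operator $P_{\rm d}(h,\theta)$ is
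\begin{itemize}
\item localized outside $(\max V_0-\epsilon,\,4+\min V_0+\epsilon)$;
\item purely absolutely continuous in $[\max V_0+\epsilon,\,4+\min V_0-\epsilon]$.
\end{itemize}
The transitions take place at the separatrices, up to $\epsilon$. This is where Das Sarma--He--Xie \cite{DHX} found them for potentials whose rate of variation tends to zero at infinity; see also \cite{SZ}.

The intuition behind Theorem \ref{t:d} is a comparison of two exponentially small quantities, as in Wilkinson \cite{Wi}. All wells of $P_{\rm c}$ have the same energy levels. The wells of $P_{\rm d}$ sit differently relative to the lattice, and their levels are detuned by the Fourier coefficients of $V$ of order $1/h$. Localization should occur when this detuning exceeds the tunnelling between the wells, which is the meaning of \eqref{eq:delta}.

\smallsection{Earlier work}
In dimension one, localization is known for analytic potentials with positive Lyapunov exponent and almost every frequency \cite{BG}. For continuous operators at low energy it goes back to Fr\"ohlich--Spencer--Wittwer \cite{FSW}, and Fedotov--Klopp \cite{FK} found transitions in an adiabatic continuous model. The recent papers \cite{GJY,WX} settle the Cantor structure of the one-dimensional spectrum for positive exponents and for typical potentials, but do not concern localization.

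On $\ZZ^n$, $n\ge2$, the theorems of Bourgain--Goldstein--Schlag \cite{BGS}, Bourgain \cite{Bo} and Jitomirskaya--Liu--Shi \cite{JLS} require large coupling. They also remove a set of frequency vectors, and so give no information on the diagonal frequencies $(h,\dots,h)$ in \eqref{eq:Pd}. On $\RR^n$, $n\ge 2$, there is absolutely continuous spectrum at high energy for trigonometric polynomials with generic frequencies \cite{KPS}. We know of no earlier proof of localization for nonseparable quasiperiodic operators on $\RR^n$, $n\geq2$, or for nonseparable $P_{\rm d}$ with $n\ge2$.

The idea of varying the potential at finer and finer scales in order to separate spectra is due to Chan \cite{Cha} and Chulaevsky \cite{Ch1,Ch2}, who used it for strongly coupled lattice operators. Our argument is closest to Chulaevsky's, and its outline is that of multiscale analysis \cite{FS,DK} with a Wegner estimate \cite{We}. There are three differences. The initial scale comes from the classical barrier and not from a large coupling. Resonances are counted uniformly in $\theta$, $E$ and $h$. Cubes of size $\ell$ on the lattice are separated by trigonometric polynomials of degree $\mathcal O(\ell)$, which together with geometrically growing scales allows analytic potentials.

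Our results say nothing about an individual potential, such as a given trigonometric polynomial. For $n\ge2$ we do not determine the spectral type at energies which are not confined.

\section{Separation of spectra of cubes}\label{s:sep}

We first justify two remarks made above. Let $E$ be confined, fix $\theta$, and let $A$ be the allowed region, a closed set. A compact component of a closed subset of $\RR^n$ is contained in a compact and relatively open subset. Hence there is a bounded open $U\ni0$ with $\partial U\cap A=\emptyset$ (take a small cube if $0\notin A$). This $U$ satisfies \eqref{eq:barrier} with some $\eta,\rho,L$ for all nearby $(E,\theta)$. Compactness gives a barrier on any compact set of confined energies.

Next, $\min V$ is a concave function of each $g_m$, hence almost surely differentiable in each of them. Its one-sided derivatives are the extreme values of $a_mY_m$ on the set of minimum points. So almost surely $V$ has just one minimum point, and $\{V\le E\}$ lies in a small ball when $E$ is close to $\min V$. Such energies are confined. In case (C) this uses \eqref{eq:Omega}, which prevents two allowed points from being at a distance in $[1,2]$.

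\subsection{Scales}
Fix $\eta,\rho,L$, a number $M\ge1$, and in case (D) the exponent $\tau$. It is enough to prove the theorems for potentials with $\|V\|_{C^1}\le M$ and for $J\subset[-M,M]$. Countably many choices of these parameters suffice, since the last inequality in \eqref{eq:delta} is strict. We call $h$ \emph{admissible} if $h\in\mathcal D_\tau$ in case (D), and if $0<h<1$ in case (C). Constants $C$, and the meaning of ``small $h$'', depend on the fixed parameters, on $\Omega$ and on $(a_m)$, but not on $k$, $\theta$, $E$ or $V$. Put
\[
p:=2b+2,\qquad r:=2p,\qquad \alpha_0:=\frac{\rho\mu}{18L},\qquad \kappa:=\frac{\alpha_0}{400r}.
\]
We define $c_n$ so that the upper bound in \eqref{eq:delta} reads $\delta<\kappa/(100p)$. Choose an integer $K\ge128r^2$, in case (C) so large that $(2K)^{\beta\nu}\le K$. For $k\ge0$ let
\begin{equation}\label{eq:scales}
\ell_0:=\lceil 2L/h\rceil,\quad \ell_k:=K^k\ell_0,\quad D_k:=2^{k+4}r\,\ell_{k+1},\quad \varepsilon_k:=e^{-\kappa\ell_k}.
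\end{equation}
Note that $D_k\le C\ell_k^2$.

For $z\in\ZZ^n$ let $P_{k,z}$ be the Dirichlet restriction of $P$ to $Q(z,\ell_k)$. In case (D) this is the compression of $P$ to $\ell^2(Q(z,\ell_k)\cap\ZZ^n)$. By comparison with the Laplacian, $P_{k,z}$ has at most $C\ell_k^n$ eigenvalues below $M+2$. We say that $z$ is \emph{$k$-resonant at $E$} if
\[
\dist(E,\Spec P_{k,z})<\varepsilon_k .
\]
Points of $\ZZ^n$ are \emph{$k$-separated} if their mutual distances exceed $3\ell_k$. A \emph{$k$-pair} consists of two $k$-separated points which are $k$-resonant at the same $E\in[-M,M]$. The goal of this section is the following property of $(V,h)$:
\begin{equation}\tag{S$_k$}
\begin{gathered}
\text{for no $\theta\in\TT^b$ does $Q(0,2D_k)$ contain $p$ $k$-pairs}\\
\text{whose $2p$ points are $k$-separated.}
\end{gathered}
\end{equation}
Different pairs may resonate at different energies. Translation by $\zeta\in\ZZ^n$ replaces $\theta$ by $\theta+h\Omega\zeta$, so (S$_k$) implies the same statement for every $Q(\zeta,2D_k)$.

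\subsection{The probabilistic estimate}
For a real trigonometric polynomial $f=\sum f_mY_m$ put $\|f\|_a^2:=\sum f_m^2/a_m^2$. The lower bounds on $a_m$ and the Diophantine conditions are used only in the next lemma, which is proved in the appendix.

\begin{lemm}\label{l:interp}
Let $h$ be small and admissible, $k\ge0$, $\theta\in\TT^b$, and $1\le s\le p$. Let $z_1,\dots,z_{2s}\in Q(0,2D_k)$ be $k$-separated. Then there are real trigonometric polynomials $f_1,\dots,f_{2s}$ with $\|f_i\|_a\le\varepsilon_k^{-1/4}$ and
\begin{equation}\label{eq:interp}
|f_i(\theta+h\Omega x)-\delta_{ij}|\le\frac1{4p},\qquad x\in X\cap Q(z_j,\ell_k).
\end{equation}
\end{lemm}

\begin{lemm}\label{l:wegner}
In the setting of Lemma \ref{l:interp}, consider the following event: $\|V\|_{C^1}\le M$, and for each $i\le s$ the operators $P_{k,z_{2i-1}}$ and $P_{k,z_{2i}}$ have eigenvalues below $M+2$ which differ by at most $4\varepsilon_k$. Its probability is at most $(C\ell_k^{2n}\varepsilon_k^{3/4})^s$.
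\end{lemm}

\begin{proof}
The eigenvalues in question have indices at most $C\ell_k^n$, which leaves $(C\ell_k^{2n})^s$ choices. Fix the indices, and let $F_i$ be the difference between the two eigenvalues in the $i$th pair. We bound the probability that $|F|\le4\varepsilon_k$, where $F=(F_1,\dots,F_s)$.

The polynomials $\tilde f_i:=f_{2i-1}$, $i\le s$, are linearly independent by \eqref{eq:interp}. Let $\xi_i\in\ell^2(\ZZ^b)$ be the finitely supported vectors $(\tilde f_{i,m}/a_m)_m$. Write $g=(g_m)$ as $g^\perp+\sum t_i\xi_i$, where the sum is the orthogonal projection of $g$ to the span of the $\xi_i$. Then
\[
V=V^\perp+\sum_{i=1}^s t_i\tilde f_i ,
\]
and $t\in\RR^s$ is independent of $V^\perp$. By Hadamard's inequality, the density of $t$ is bounded by
\[
(2\pi)^{-s/2}\det(\langle\xi_i,\xi_j\rangle)^{1/2}\le\prod_i\|\tilde f_i\|_a\le\varepsilon_k^{-s/4}.
\]
Fix $V^\perp$ and change $t$ to $t'$. By \eqref{eq:interp}, the potential changes by $t_i'-t_i$ on $Q(z_{2i-1},\ell_k)$ and by $0$ on $Q(z_{2i},\ell_k)$, in each case up to an error of at most $|t-t'|/4$. The min-max principle gives
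\[
|F(t')-F(t)-(t'-t)|\le\tfrac12|t'-t| .
\]
Hence $\{t:|F(t)|\le4\varepsilon_k\}$ has diameter at most $16\varepsilon_k$, and so volume at most $(16\varepsilon_k)^s$.
\end{proof}

\begin{lemm}\label{l:S}
For almost every $V$ with $\|V\|_{C^1}\le M$ there is $h_0>0$ such that {\rm (S$_k$)} holds for all $k\ge0$ and all admissible $h<h_0$.
\end{lemm}

\begin{proof}
For a large integer $\ell$, let $H_\ell$ be the set of admissible $h$ with $\ell_0=\ell$. The scales \eqref{eq:scales} are the same for all $h\in H_\ell$. Fix $k$. There is a subset $\mathcal N\subset\TT^b\times H_\ell$ with at most $(CD_k/\varepsilon_k)^{b+1}$ elements and the following property. For each $(\theta,h)\in\TT^b\times H_\ell$ there is $(\theta',h')\in\mathcal N$ such that
\[
|V(\theta+h\Omega x)-V(\theta'+h'\Omega x)|\le\varepsilon_k\quad\text{whenever }|x|\le3D_k,\ \|V\|_{C^1}\le M .
\]
If (S$_k$) fails for some $h\in H_\ell$, then the event of Lemma \ref{l:wegner}, with $s=p$, occurs at a point of $\mathcal N$ for one of at most $(CD_k)^{2pn}$ choices of centres. The probability of this is at most
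\[
C\ell_k^{C}\varepsilon_k^{3p/4-b-1}\le C\ell_k^Ce^{-\kappa\ell_k},
\]
because $3p/4-b-1=(b+1)/2\ge1$. With $\ell_k=K^k\ell$, the right hand side is summable over $k$ and $\ell$. The Borel--Cantelli lemma completes the proof.
\end{proof}

\section{Proof of the localization results}\label{s:proof}

In this section $V$ is fixed, $\|V\|_{C^1}\le M$, and $V$ has an $(\eta,\rho,L)$-barrier on $J\subset[-M,M]$. We assume that $h$ is small and that (S$_k$) holds for all $k$. Let $E\in J$ and $\theta\in\TT^b$ be arbitrary, and let $u$ be a real solution of $Pu=Eu$ on $X$, with no condition at infinity. We write
\[
[u]_A:=\sup_{A\cap X}|u|,\qquad A\subset\RR^n .
\]

\subsection{Local estimates}
In case (C) we will use the interior elliptic estimates
\begin{equation}\label{eq:ell}
|u(x)|\le C\|u\|_{L^2(Q(x,1))},\qquad |\nabla u(x)|\le C[u]_{Q(x,1)} .
\end{equation}
The first of them is trivially true in case (D).

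\begin{lemm}\label{l:local}
Let $x\in X$.
\begin{itemize}
\item[(a)] If $t\ge1$ and $\dist(E-V(\theta+h\Omega y),S)\ge\eta$ for all $y\in Q(x,t)$, then $|u(x)|\le Ce^{-\mu t}[u]_{Q(x,t)}$.
\item[(b)] Suppose that $z\in\ZZ^n$ is not $k$-resonant at $E$, and that $U$ is open with $x\in U\subset Q(z,\ell_k-3)$. Then $|u(x)|\le C\ell_k^{n/2}\varepsilon_k^{-1}[u]_{\partial U+Q(0,3)}$.
\end{itemize}
\end{lemm}

\begin{proof}
(a) Since the cube is connected, either $V-E\ge\eta$ on all of it, or we are in case (D) and $E-V\ge4n+\eta$ on all of it. Multiplying $u(y)$ by $(-1)^{y_1+\dots+y_n}$ reduces the second possibility to the first. The function $w(y):=\sum_j\cosh\mu(y_j-x_j)$ satisfies $\Delta w=\eta w$, so it is a positive supersolution. We have $w(x)=n$, and $w\ge\cosh\mu\lfloor t\rfloor$ on the boundary of $Q(x,\lfloor t\rfloor)$. The maximum principle gives (a).

(b) In case (D) let $\chi=1_U$. In case (C) let $\chi$ be a smooth function equal to $1$ on $U+Q(0,1)$, supported in $\overline U+Q(0,2)$, and with first and second derivatives bounded by a constant depending only on $n$. Then $\chi u$ is in the domain of $P_{k,z}$, and $(P_{k,z}-E)\chi u=[-\Delta,\chi]u$. This function is bounded pointwise by $C[u]_{\partial U+Q(0,3)}$; in case (C) we use \eqref{eq:ell}. Hence
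\[
|u(x)|\le C\|\chi u\|_{L^2}\le C\varepsilon_k^{-1}\ell_k^{n/2}[u]_{\partial U+Q(0,3)} .\qedhere
\]
\end{proof}

\subsection{Chains}
For $x\in X$ let $\bar x\in\ZZ^n$ be a nearest integer point, and put
\[
\mathcal R_k:=\{x\in X:\ \bar x\text{ is $k$-resonant at }E\},\qquad j(x):=\min\{k:x\notin\mathcal R_k\},
\]
with $\min\emptyset=\infty$. By (S$_k$), a $k$-separated set of $k$-resonant points in $Q(\bar x,2D_k)$ has fewer than $r=2p$ elements. Taking a maximal such set, we see that for every $x\in X$,
\begin{equation}\label{eq:sparse}
\mathcal R_k\cap Q(x,D_k)\ \text{ is covered by fewer than $r$ cubes of radius $4\ell_k$.}
\end{equation}
A \emph{$k$-chain} is a sequence $x_0,\dots,x_N\in X$ such that
\[
j(x_i)\le k,\qquad |x_{i+1}-x_i|\le2\ell_{j(x_i)},\qquad 0\le i<N .
\]
Long steps can only start from the sparse sets $\mathcal R_k$. As a result, a chain moves essentially no faster than one which makes only short steps.

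\begin{lemm}\label{l:chain}
Every $k$-chain satisfies $|x_N-x_0|\le4\ell_0N+4r\ell_k$.
\end{lemm}

\begin{proof}
Let $v_0:=2\ell_0$ and $v_k:=v_{k-1}/(1-2^{-k-1})$, so that $v_k\le4\ell_0$. We prove by induction that $k$-chains satisfy
\begin{equation}\label{eq:speed}
|x_N-x_0|\le v_kN+4r\ell_k .
\end{equation}
This is clear for $k=0$. Let $k\ge1$, and suppose first that $x_i\in Q(x_0,D_{k-1})$ for all $i<N$. The points $x_i$ with $i<N$ and $j(x_i)=k$ belong to $\mathcal R_{k-1}$. By \eqref{eq:sparse} they lie in fewer than $r$ cubes of radius $4\ell_{k-1}$.

Follow the chain up to the first such point $x_i$, and choose one of these cubes containing it. Let $i'<N$ be the last index for which $x_{i'}$ is in that cube and $j(x_{i'})=k$. Then
\[
|x_{i'+1}-x_i|\le8\ell_{k-1}+2\ell_k\le3\ell_k .
\]
Jump from $x_i$ to $x_{i'+1}$ and repeat. No cube is used twice. So we obtain at most $r$ jumps and at most $r+1$ chains which are $(k-1)$-chains, with at most $N$ steps in total. Since $K\ge4(r+1)$,
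\begin{equation}\label{eq:piece}
|x_N-x_0|\le v_{k-1}N+4r(r+1)\ell_{k-1}+3r\ell_k\le v_{k-1}N+4r\ell_k .
\end{equation}

Now cut a general $k$-chain into pieces, ending each piece as soon as its distance from its own starting point exceeds $D_{k-1}$. The bound \eqref{eq:piece} applies to every piece. A piece other than the last one, with $N'$ steps, has displacement $d>D_{k-1}=2^{k+1}\cdot4r\ell_k$. Hence $d\le v_{k-1}N'+2^{-k-1}d$, that is, $d\le v_kN'$. Adding these bounds, and using \eqref{eq:piece} for the last piece, gives \eqref{eq:speed}.
\end{proof}

\subsection{Decay away from resonances}

\begin{lemm}\label{l:decay}
For all $k\ge0$ and $x\in X$:
\begin{itemize}
\item[(a$_k$)] if $x\notin\mathcal R_k$, then $|u(x)|\le\min(e^{-\alpha_0\ell_0},\varepsilon_k)\,[u]_{Q(x,2\ell_k)}$;
\item[(b$_k$)] if $t\ge8r\ell_k$ and $Q(x,t)\cap\mathcal R_k=\emptyset$, then $|u(x)|\le e^{-\alpha_0t/8}\,[u]_{Q(x,t+2\ell_k)}$.
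\end{itemize}
\end{lemm}

\begin{proof}
Since $\kappa\le\alpha_0\le\kappa K$, the minimum in (a$_k$) equals $e^{-\alpha_0\ell_0}$ for $k=0$ and $\varepsilon_k$ for $k\ge1$.

\emph{Proof of {\rm (a$_0$)}.} Let $U_0$ be the set in \eqref{eq:barrier} for the phase $\theta+h\Omega x$, and put $U:=x+h^{-1}U_0$. For small $h$ we have $U\subset Q(\bar x,\ell_0-3)$. If $y\in X$ is within distance $3$ of $\partial U$, then Lemma \ref{l:local}(a) applies in $Q(y,\rho/2h)$, and this cube is contained in $Q(x,2\ell_0)$. Since $\ell_0\le3L/h$, we have $\mu\rho/2h\ge3\alpha_0\ell_0$. Lemma \ref{l:local}(b) now gives, for small $h$,
\[
|u(x)|\le C\ell_0^{n/2}e^{\kappa\ell_0}e^{-3\alpha_0\ell_0}[u]_{Q(x,2\ell_0)}\le e^{-\alpha_0\ell_0}[u]_{Q(x,2\ell_0)} .
\]

\emph{{\rm (a$_0$),\dots,(a$_k$)} imply {\rm (b$_k$)}.} Start from $x_0=x$. As long as $x_i\in Q(x,t)$, we have $j(x_i)\le k$. So there is $x_{i+1}\in X\cap Q(x_i,2\ell_{j(x_i)})$ with
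\[
|u(x_i)|\le e^{-\alpha_0\ell_0}|u(x_{i+1})| .
\]
If this $k$-chain never leaves $Q(x,t)$, then $u(x)=0$, as $u$ is bounded on that cube. Otherwise it leaves for the first time at a point $x_N\in Q(x,t+2\ell_k)$. Lemma \ref{l:chain} gives $4\ell_0N\ge t-4r\ell_k\ge t/2$, and (b$_k$) follows.

\emph{{\rm (b$_k$)} implies {\rm (a$_{k+1}$)}.} Put $\ell:=\ell_{k+1}\le D_k$. By \eqref{eq:sparse}, the numbers $|y-x|$, $y\in\mathcal R_k\cap Q(x,\ell)$, lie in fewer than $r$ intervals of length $8\ell_k$. Divide $[0,\ell/2]$ into $2r$ closed intervals of length $\ell/4r>8\ell_k$. Each of the former intervals meets at most two of the latter. Hence one of the latter, say $[s-w,s+w]$ with $w=\ell/8r$, contains no such number.

Let $U$ be the interior of $Q(x,s)$, and put $t:=w/2$. Then $t\ge8r\ell_k\ge3$, by the choice of $K$. If $y\in X$ is within distance $3$ of $\partial U$, then $Q(y,t)$ misses $\mathcal R_k$, and (b$_k$) gives
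\[
|u(y)|\le e^{-\alpha_0\ell/(128r)}[u]_{Q(x,2\ell)}\le e^{-3\kappa\ell}[u]_{Q(x,2\ell)} .
\]
If $x\notin\mathcal R_{k+1}$, Lemma \ref{l:local}(b) yields
\[
|u(x)|\le C\ell^{n/2}e^{-2\kappa\ell}[u]_{Q(x,2\ell)}\le\varepsilon_{k+1}[u]_{Q(x,2\ell)} .
\]
The last inequality holds for all $k$ at once when $h$ is small, since $\ell\ge\ell_0$.
\end{proof}

\subsection{Proofs of Theorems \ref{t:d} and \ref{t:c}}
By Lemma \ref{l:S}, the standing assumptions of this section hold almost surely for all admissible $h<h_0$. Let $\mathcal G$ be the set of $E\in J$ for which $Pu=Eu$ has a nonzero polynomially bounded solution, which can be taken real. The set $\mathcal G$ carries the restriction to $J$ of every spectral measure of $P$; see \cite[Theorem 7.1]{Ki} and \cite[\S C.5]{Si}.

\smallsection{Proof of (ii)}
Let $E\in\mathcal G$, and choose $x$ with $u(x)\ne0$. The right hand side of (a$_k$) tends to $0$ as $k\to\infty$, so $x\in\mathcal R_k$ for all large $k$. Therefore
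\[
\mathcal G\subset\bigcup_{z\in\ZZ^n}\ \bigcup_{k_0\ge0}\ \bigcap_{k\ge k_0}\{E\in J:\dist(E,\Spec P_{k,z})<\varepsilon_k\}.
\]
The set in braces is covered by $C\ell_k^n$ intervals of length $2e^{-\kappa\ell_k}$. Hence $\mathcal G$ has Hausdorff dimension zero.

\smallsection{Proof of (i)}
Put $W_k:=128r\ell_{k+1}=2^{3-k}D_k$. Let $\mathcal B_k$ be the open set of $\theta$ for which $Q(0,W_k)$ contains a $k$-pair. Fix $\theta$ and $k\ge3$, and consider the points $\zeta\in\ZZ^n\cap Q(0,D_k)$ with $\theta+h\Omega\zeta\in\mathcal B_k$. For each of them, $Q(\zeta,W_k)\subset Q(0,2D_k)$ contains a $k$-pair for $P(h,\theta)$. By (S$_k$), there cannot be $p$ such points at mutual distances greater than $3W_k$. So their number is at most $p(6W_k+1)^n$. Integration in $\theta$ gives
\[
|\mathcal B_k|\le p\Big(\frac{6W_k+1}{2D_k+1}\Big)^n\le C2^{-nk}.
\]
Thus almost every $\theta$ has the property
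\begin{equation}\label{eq:good}
\theta\notin\mathcal B_k\quad\text{for all sufficiently large }k .
\end{equation}

Fix such a $\theta$. Let $x,y\in X$, with $|y|$ large and $|x|\le|y|/2$. Choose $k$ with $64r\ell_k\le|y|<64r\ell_{k+1}$, and put $t:=|y|/8\ge8r\ell_k$. For any $E\in J$, at least one of $Q(x,t)$ and $Q(y,t)$ misses $\mathcal R_k$, since otherwise $Q(0,W_k)$ would contain a $k$-pair. Applying (b$_k$) in that cube, we obtain
\begin{equation}\label{eq:final}
|u(x)u(y)|\le e^{-\alpha_0|y|/64}\,[u]^2_{Q(0,2|y|)} .
\end{equation}
The threshold for $|y|$ does not depend on $E$ or $u$.

If $u$ is polynomially bounded, we choose $x$ with $u(x)\neq0$ and see from \eqref{eq:final} that $u$ decays exponentially. Hence $\mathcal G$ consists of eigenvalues, and the spectrum in $J$ is pure point. Let $u_j$ be a real orthonormal basis of eigenfunctions of the range of $1_J(P)$. We have $1_J(P)\le Ce^{-P}$, and the kernel of $e^{-P}$ is bounded. Together with \eqref{eq:ell}, this gives
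\[
\sum_j[u_j]^2_{Q(0,R)}\le C\sum_j\|u_j\|^2_{L^2(Q(0,R+1))}\le CR^n,\qquad R\ge1 .
\]
Summing \eqref{eq:final} over $j$ proves \eqref{eq:loc} with $\alpha=\alpha_0/100$ for large $|y|$. For the remaining $y$, the last bound suffices.

\smallsection{A prescribed phase}
Fix $\theta$ and a small admissible $h$. Lemma \ref{l:wegner} with $s=1$ gives
\[
\PP\big(\|V\|_{C^1}\le M,\ \theta\in\mathcal B_k\big)\le CD_k^{2n}\ell_k^{2n}\varepsilon_k^{3/4}
\]
for $k\ge3$, and this is summable in $k$. So \eqref{eq:good} holds for almost every $V$ with $\|V\|_{C^1}\le M$. By Fubini's theorem, for almost every such $V$ it holds for almost every small admissible $h$. The deduction of localization from \eqref{eq:good} is unchanged. \qed

\section{Extended states in dimension one}

We now prove Theorem \ref{t:ac}. Let
\[
A(t):=\begin{pmatrix}2+V(t)-E&-1\\1&0\end{pmatrix},
\]
and let $\mathcal L(y)\ge0$ be the Lyapunov exponent of the cocycle $A(\cdot+iy)$ over the rotation by the irrational number $h$. We use three results of Avila.
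\begin{itemize}
\item The function $\mathcal L$ is even, convex and piecewise linear, with slopes in $2\pi\ZZ$ \cite{Av1}.
\item If $\mathcal L$ is constant and positive near $0$, then $E$ is not in the spectrum \cite{Av1}.
\item Call $E$ subcritical if $\mathcal L$ vanishes near $0$. For almost every $\theta$, the spectral measures restricted to the set of subcritical energies are absolutely continuous \cite{Av2,Av3}.
\end{itemize}
It therefore suffices to show that, uniformly for $E\in J$,
\begin{equation}\label{eq:Lh}
\mathcal L(h)\le Ch^2 .
\end{equation}
Indeed, by convexity the slope of $\mathcal L$ at $0+$ is then at most $Ch$, so it vanishes for small $h$. Every point of the spectrum in $J$ is then subcritical.

For $E\in J$ and real $t$, the trace of $A(t)$ lies in a compact subset of $(-2,2)$. Hence there are real analytic maps $B:\TT\to SL(2,\RR)$ and $\varphi:\TT\to\RR\setminus\pi\ZZ$ with $B^{-1}AB=R_\varphi$, the rotation by the angle $\varphi$. They extend to a fixed complex strip, uniformly in $E$, and the error terms below are uniform in a smaller strip. Write
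\[
-B^{-1}B'=\varphi_1R_{\pi/2}+Z,
\]
where $\varphi_1$ is real on $\TT$ and $Z$ is symmetric and traceless. Conjugation by $R_\varphi$ acts on symmetric traceless matrices as the rotation by $2\varphi\notin2\pi\ZZ$. So $G-R_\varphi GR_{-\varphi}=Z$ has an analytic symmetric traceless solution $G$. With $B_1:=Be^{hG}$, Taylor's formula gives
\[
B_1(t+h)^{-1}A(t)B_1(t)=R_{\psi(t)}+\mathcal O(h^2),\qquad \psi:=\varphi+h\varphi_1 .
\]
In a fixed orthonormal basis, $R_\psi=\diag(e^{i\psi},e^{-i\psi})$. For real $t$,
\[
\operatorname{Im}\psi(t+ih)=h\varphi'(t)+\mathcal O(h^2)=\varphi(t+h)-\varphi(t)+\mathcal O(h^2).
\]
After a further conjugation by $\diag(e^{-\varphi(t)},e^{\varphi(t)})$, the cocycle $A(\cdot+ih)$ thus has norm at most $1+Ch^2$. This proves \eqref{eq:Lh}. \qed

\section*{Appendix: Construction of the interpolating polynomials}
\renewcommand{\theequation}{A.\arabic{equation}}
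\setcounter{equation}{0}

We prove Lemma \ref{l:interp}. Write $\ell=\ell_k$ and $D=D_k$. The cubes $Q(z_j,\ell)$ lie in $Q(0,3D)$, and their mutual distances exceed $\ell$. If $f$ has only frequencies $|m|\le N$, then
\begin{equation}\label{eq:norm}
\|f\|_a\le\|f\|_{L^\infty}\big/\min_{|m|\le N}a_m .
\end{equation}

\smallsection{Case (C)}
Points $x,x'$ in different cubes satisfy $1\le h|x-x'|\le6hD\le C(2K)^k$. By \eqref{eq:Omega}, the images of the cubes under $x\mapsto\theta+h\Omega x$ are at mutual distances at least $\sigma:=c(2K)^{-k\nu}$ in $\TT^b$. Take a $\sigma^{-1}$-Lipschitz function $\TT^b\to[0,1]$ which equals $1$ on the $i$th image and $0$ on the others. Its convolution with a product of Jackson kernels of degree $N\le C/\sigma$ takes values in $[0,1]$ and satisfies \eqref{eq:interp}. Call it $f_i$. By \eqref{eq:norm} and the choice of $K$,
\[
\log\|f_i\|_a\le C(2K)^{k\beta\nu}\le CK^k .
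\]
The constant does not depend on $h$ or $k$. So the right hand side is at most $\kappa\ell_0K^k/4=\kappa\ell/4$ when $h$ is small.

\smallsection{Case (D)}
Here the degree has to be $\mathcal O(\ell)$, although the points to be separated can be much closer than $1/\ell$. The construction is based on a one-dimensional statement.

\begin{lemm}\label{l:1d}
Let $h\in\mathcal D_\tau$ be small, and let $I,I'\subset[-3D,3D]$ be disjoint sets of $2\ell+1$ consecutive integers. There is a real trigonometric polynomial $w$ on $\TT$, of degree at most $6\ell$, such that
\[
w(h\gamma)=1\ \ (\gamma\in I),\qquad w(h\gamma)=0\ \ (\gamma\in I'),\qquad \log\|w\|_{L^\infty}\le C\ell^{1-1/\tau}\log\ell .
\]
\end{lemm}

\begin{proof}
Let $q\le\ell<q_+$ be consecutive denominators of convergents of $h$. The number $\lfloor1/h\rfloor\le\ell$ is such a denominator, so $q\ge1/(2h)$. The definition of $\mathcal D_\tau$ gives
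\[
(3q)^{-\tau}\le\dist(qh,\ZZ)<1/q_+<1/\ell .
\]
Hence $q\ge\ell^{1/\tau}/3$.

Extend $I$ and $I'$, away from each other, so that each consists of $\lceil(2\ell+1)/q\rceil\le9\ell^{1-1/\tau}$ blocks of $q$ consecutive integers. Their union $\Gamma$ now has at most $6\ell$ elements and diameter at most $8D$. Since $1/h\le D$, the nodes $\zeta_\gamma:=e^{2\pi ih\gamma}$, $\gamma\in\Gamma$, are at mutual distances at least $\sigma:=(9D)^{-\tau}$. Put
\[
\Lambda(t):=\log\max(|1-e^{2\pi it}|,\sigma).
\]
This function has total variation $2\log(2/\sigma)$. Also $0\le\int_\TT\Lambda\le\sigma$, because $\log|1-e^{2\pi it}|$ has mean zero.

The Denjoy--Koksma inequality \cite[VI.3.1]{He} states that a sum of $\Lambda$ over $q$ consecutive points of an orbit of the rotation by $h$ differs from $q\int_\TT\Lambda$ by at most the total variation of $\Lambda$. Applying it to each block, and using $D\le C\ell^2$, we get
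\begin{equation}\label{eq:DK}
\Big|\sum_{\gamma\in\Gamma}\Lambda(t-h\gamma)\Big|\le\Xi:=C\ell^{1-1/\tau}\log\ell,\qquad t\in\TT .
\end{equation}
Since $\Lambda\ge\Lambda(0)=\log\sigma$, it follows that for $\gamma\in\Gamma$ and $t\in\TT$,
\[
\prod_{\gamma'\ne\gamma}|e^{2\pi it}-\zeta_{\gamma'}|\le\frac{e^{\Xi}}{\sigma},\qquad
\prod_{\gamma'\ne\gamma}|\zeta_\gamma-\zeta_{\gamma'}|=\exp\sum_{\gamma'\ne\gamma}\Lambda(h\gamma-h\gamma')\ge\frac{e^{-\Xi}}{\sigma},
\]
where $\gamma'$ runs over $\Gamma$. So every Lagrange polynomial for these nodes is bounded by $e^{2\Xi}$ on the unit circle, and we can take
\[
w(t):=\operatorname{Re}\sum_{\gamma\in I}\ \prod_{\gamma'\ne\gamma}\frac{e^{2\pi it}-\zeta_{\gamma'}}{\zeta_\gamma-\zeta_{\gamma'}} .\qedhere
\]
\end{proof}

For $j\ne i$, the cubes $Q(z_i,\ell)$ and $Q(z_j,\ell)$ have disjoint projections to some coordinate axis, say the one with index $l(i,j)$. Let $w_{ij}$ be given by Lemma \ref{l:1d}, with $I$ and $I'$ the integer points of these two projections. Then
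\[
f_i(t):=\prod_{j\ne i}w_{ij}\big(t_{l(i,j)}-\theta_{l(i,j)}\big)
\]
satisfies \eqref{eq:interp} with no error, and has only frequencies $|m|\le12p\ell$. By \eqref{eq:norm} and \eqref{eq:delta},
\[
\log\|f_i\|_a\le12p\delta\ell+C\ell^{1-1/\tau}\log\ell\le\kappa\ell/4
\]
for small $h$, since $\delta<\kappa/(100p)$ and $\ell\ge2/h$. This completes the proof of Lemma \ref{l:interp}. \qed

\end{document}
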